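\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corol}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\re}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\def\Xint#1{\mathchoice
  {\XXint\displaystyle\textstyle{#1}}{\XXint\textstyle\scriptstyle{#1}}%
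  {\XXint\scriptstyle\scriptscriptstyle{#1}}{\XXint\scriptscriptstyle\scriptscriptstyle{#1}}\!\int}
\def\XXint#1#2#3{{\setbox0=\hbox{$#1{#2#3}{\int}$}\vcenter{\hbox{$#2#3$}}\kern-.5\wd0}}
\def\avgint{\Xint-}

\begin{document}

\title[Riesz transforms without Poincar\'e inequalities]{On the Riesz transform and the gradient of the heat semigroup without Poincar\'e inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 42B37, 58J35, 31C25, 35J70}
\keywords{Riesz transforms, gradient of the semigroup, harmonic functions, Poincar\'e inequalities, Muckenhoupt weights, Dirichlet spaces}

\begin{abstract}
We study the Riesz transform $\nabla L^{-1/2}$ on $L^p$, $p>2$, on a complete manifold (or a Dirichlet space) that is doubling and has a Gaussian upper bound for its heat kernel. Auscher, Coulhon, Duong and Hofmann proved that if the $L^2$-Poincar\'e inequality also holds, then the estimate
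\[
\|\nabla e^{-tL}f\|_{q}\lesssim t^{-1/2}\|f\|_{q}
\]
implies that the Riesz transform is bounded on $L^p$ for $2<p<q$. Later extensions have all assumed or implied some inequality of Poincar\'e or reverse H\"older type. We prove the implication with no such hypothesis. Consequently the Riesz transform, the gradient of the semigroup and the interior gradient estimate for harmonic functions have the same critical exponent. The restriction $p<q$ cannot be removed.

This is a special case of estimates on $L^p(v\,d\mu)$ for $v\in A_p\cap RH_{(q/p)'}$. These also yield reverse inequalities and, by a change of measure, unweighted square root estimates for weighted Laplacians.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section:intro}

We study the Riesz transform $\nabla L^{-1/2}$, where $L\ge0$ is the Laplace--Beltrami operator of a complete, connected, non-compact Riemannian manifold $X$ with volume measure $\mu$. We assume that $\mu$ is doubling and that the kernel of $e^{-tL}$ has a Gaussian upper bound:
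\begin{gather}
\mu(B(x,2r))\le C\mu(B(x,r)),\tag{$D$}\label{D}\\
p_t(x,y)\le \frac{C}{\mu(B(x,\sqrt t))}\,e^{-c\,d(x,y)^2/t}.\tag{$UE$}\label{UE}
\end{gather}
Under these hypotheses Coulhon and Duong~\cite{CD99} proved that
\begin{equation}
\|\nabla u\|_p\lesssim\|L^{1/2}u\|_p\tag{$R_p$}
\end{equation}
for $1<p\le2$, and showed that this can fail for $p>2$. For such $p$ there are two natural necessary conditions. The first is the estimate
\begin{equation}
\|\nabla e^{-tL}f\|_p\lesssim t^{-1/2}\|f\|_p,\qquad t>0.\tag{$G_p$}
\end{equation}
The second is that for every ball $B$ and every $h$ harmonic in $2B$,
\begin{equation}
\bigg(\avgint_B|\nabla h|^p\,d\mu\bigg)^{1/p}\lesssim\frac1{r(B)}\bigg(\avgint_{2B}|h|^2\,d\mu\bigg)^{1/2}.\tag{$H_p$}
\end{equation}
Each of these involves one scale at a time, while the Riesz transform is a sum over all scales. The problem of whether such estimates are also sufficient goes back to~\cite{CD03,ACDH}.

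The fundamental result is due to Auscher, Coulhon, Duong and Hofmann~\cite{ACDH}. They showed that if the scale invariant $L^2$-Poincar\'e inequality holds, then $(G_q)$ implies $(R_p)$ for $2<p<q$. Shen~\cite{Shen} and Auscher and Coulhon~\cite{AC} related $(R_p)$ to the reverse H\"older inequality for harmonic functions,
\begin{equation}\label{eqn:RH}
\bigg(\avgint_B|\nabla h|^q\,d\mu\bigg)^{1/q}\lesssim\bigg(\avgint_{2B}|\nabla h|^2\,d\mu\bigg)^{1/2},
\end{equation}
which is what $(H_q)$ becomes after an application of the Poincar\'e inequality. In the same setting, Coulhon, Jiang, Koskela and Sikora~\cite{CJKS} proved that $(R_p)$, $(G_p)$ and $(H_p)$ are equivalent.

However, neither the Poincar\'e inequality nor \eqref{eqn:RH} is necessary. The connected sum $\re^n\#\re^n$, $n\ge3$, satisfies \eqref{D} and \eqref{UE}, and $(R_p)$ holds there exactly when $1<p<n$~\cite{CCH}. Yet a bounded, non-constant harmonic function on this manifold violates the Poincar\'e inequality, and also \eqref{eqn:RH} for every $q>2$.

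Several authors have weakened the hypothesis. Bernicot and Frey~\cite{BF} replaced it by \eqref{eqn:RH} or by an $L^q$-Poincar\'e inequality. (In the presence of $(G_q)$ the latter implies the $L^2$ inequality~\cite{BCF}.) Jiang~\cite{Jiang} treated exponents below the lower volume growth exponent, assuming the Poincar\'e inequality outside a compact set. He also treated exponents above the doubling exponent, where the Poincar\'e inequality follows from $(G_q)$. To the best of our knowledge, it has remained open whether \eqref{D} and \eqref{UE} alone suffice. We show that they do. The following is a special case of our main result (see Theorem~\ref{thm:main}).

\begin{theor}\label{thm:special}
Let $X$ satisfy \eqref{D} and \eqref{UE}, and let $2<q<\infty$. If either $(G_q)$ or $(H_q)$ holds, then the Riesz transform is bounded on $L^p(\mu)$ for all $1<p<q$. Consequently,
\[
\sup\{p:(R_p)\text{ holds}\}=\sup\{p:(G_p)\text{ holds}\}=\sup\{p:(H_p)\text{ holds}\}.
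\]
\end{theor}

\begin{remark}
The range of $p$ is sharp. On $\re^n\#\re^n$ the estimate $(G_n)$ holds (see Sharma and Sikora~\cite{SS}), but $(R_n)$ fails~\cite{CCH}. Our proof uses both \eqref{D} and \eqref{UE}, and we do not address manifolds on which they fail.
\end{remark}

Our weighted estimates parallel those in the treatment of degenerate elliptic operators by Cruz-Uribe, Martell and Rios~\cite{CMR}, which builds on the work of Auscher and Martell~\cite{AM1,AM4}. In~\cite{CMR} the operator is studied on its own space of homogeneous type. Higher integrability of gradients on balls is converted into estimates on $L^p(v\,d\mu)$, where $v$ satisfies a Muckenhoupt and a reverse H\"older condition. Estimates for another measure then follow from a suitable choice of $v$. We obtain the same class of weights, and use this change of measure in Section~\ref{section:reverse}. Without a Poincar\'e inequality we must replace the step, used in Sections~8 and~9 of~\cite{CMR}, that passes from the oscillation of a function to its gradient.

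We do so in two stages. First, the Faber--Krahn inequality shows that on most of a ball a function takes its values in a bounded number of short intervals. Its oscillation can therefore be large only because of the gaps between these intervals. Unless the gradient is extremely large, there is a smaller scale at which the gaps carry little energy, and at that scale they can be cut out. This gives a substitute for \eqref{eqn:RH}, at the cost of descending through many scales. Second, we show that this cost is affordable. We split $L^{-1/2}f$ into finitely many blocks of scales, each with small square function. The substitute shows that the gradients of different blocks are large on almost disjoint sets. Since $p>2$, the best constant in the inequality can then be absorbed.

Several of our tools are borrowed. Truncating a function in its range is Maz'ya's method (see~\cite{BCLS}). Approximation by harmonic functions with small $L^2$ errors is in the spirit of Caffarelli and Peral~\cite{CP} and Shen~\cite{Shen}. The division into blocks resembles the extrapolation of Carleson measures (see~\cite{HM}). Compactly supported reproducing formulas are used as in~\cite{AMM}.

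The paper is arranged as follows. Section~\ref{section:prelim} describes the setting and collects known facts. In Section~\ref{section:harmonic} we show that $(G_q)$ implies $(H_q)$, and extend $(H_q)$ to the Poisson equation. Sections~\ref{section:RH} and~\ref{section:atoms} carry out the two stages just described. In Section~\ref{section:riesz} we deduce the weighted estimates for the Riesz transform, and in Section~\ref{section:reverse} the reverse inequalities and the unweighted estimates.

\section{Preliminaries}\label{section:prelim}

All functions are real-valued. Balls are open, $r(B)$ is the radius of $B$, and $\lambda B$ is the concentric ball of radius $\lambda r(B)$. Integrals, averages and the norms $\|\cdot\|_p$ are taken with respect to $\mu$. Implicit constants may depend on the constants in \eqref{D}, \eqref{UE} and $(H_q)$, and on fixed exponents and weights.

\subsection*{Dirichlet spaces}
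Our arguments apply in the following setting. Let $X$ be a locally compact, separable, connected, non-compact metrizable space, and let $\mu$ be a Radon measure with full support. Let
\[
\E(u_1,u_2)=\int\nabla u_1\cdot\nabla u_2\,d\mu
\]
be a strongly local, regular Dirichlet form with a carr\'e du champ. Denote its domain by $H^1$ and its generator by $L\geq 0$, so that $\|L^{1/2}u\|_2=\|\nabla u\|_2$. We assume that the intrinsic distance $d$ is complete and induces the topology of $X$. Then $d$ is geodesic, closed balls are compact, the usual Leibniz and chain rules hold, and Lipschitz cut-off functions are available~\cite{Sturm}. This includes complete weighted manifolds, and the degenerate elliptic operators of~\cite{CMR} when the coefficients are real and symmetric.

From now on we assume \eqref{D} and \eqref{UE}. Since $X$ is connected and unbounded, there exist $0<D'\le D$ such that
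\begin{equation}\label{eqn:doubling}
\lambda^{D'}\mu(B)\lesssim\mu(\lambda B)\lesssim\lambda^{D}\mu(B),\qquad\lambda\ge1.
\end{equation}
In particular $\mu(X)=\infty$, and so by \eqref{UE}, $L$ is injective on $L^2$.

Given a ball $B$, let $H^1(B)$ consist of the functions that are locally in $H^1$ on $B$ and satisfy $u,|\nabla u|\in L^2(B)$. Let $H^1_0(B)$ be the closure in $H^1$ of the functions with compact support in $B$. For $u\in H^1(B)$, we say that $Lu=g$ in $B$ if $\E(u,\xi)=\int g\xi$ for all $\xi\in H^1_0(B)$. If $g=0$ we call $u$ harmonic in $B$.

\subsection*{The Faber--Krahn inequality}
For every ball $B$ and $u\in H^1_0(B)$,
\begin{equation}\label{eqn:FK}
\int u^2\lesssim r(B)^2\bigg(\frac{\mu(\{u\ne0\})}{\mu(B)}\bigg)^{2/D}\int|\nabla u|^2.
\end{equation}
This is well known~\cite{Grigoryan}, and the proof is short. With $S=\{u\neq0\}$, the spectral theorem and \eqref{UE} give
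\[
\|u\|_2\le\|u-e^{-tL}u\|_2+\|e^{-tL}u\|_2\le\sqrt t\,\|\nabla u\|_2+C\sup_{y\in B}\bigg(\frac{\mu(S)}{\mu(B(y,\sqrt t))}\bigg)^{1/2}\|u\|_2.
\]
By \eqref{eqn:doubling} the last term can be absorbed if $\sqrt t$ is a large multiple of $r(B)(\mu(S)/\mu(B))^{1/D}$.

It follows from \eqref{eqn:FK} that the Dirichlet problem is uniquely solvable in every ball. In particular, if $|g|\le\Gamma$, the solution $\omega\in H^1_0(B)$ of $L\omega=g$ in $B$ satisfies
\begin{equation}\label{eqn:dirichlet}
\bigg(\avgint_B\omega^2\bigg)^{1/2}+r(B)\bigg(\avgint_B|\nabla\omega|^2\bigg)^{1/2}\lesssim r(B)^2\,\Gamma.
\end{equation}

\subsection*{Finite propagation speed}
The operators $\cos(t\sqrt L)$ propagate with speed at most one~\cite{Sikora}. Hence, if $\psi$ is even and $\widehat\psi$ is integrable and supported in $(-1,1)$, then $\psi(r\sqrt L)$ enlarges supports by less than $r$. If $\psi$ is also a Schwartz function we call it \emph{admissible}. In this case
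\begin{equation}\label{eqn:kernel}
|\psi(r\sqrt L)f(x)|\lesssim\avgint_{B(x,r)}|f|.
\end{equation}
Indeed, for $k>D/4$, \eqref{UE} shows that the kernel of $(1+r^2L)^{-k}$ at $x$ has $L^2$ norm at most $C\mu(B(x,r))^{-1/2}$. Since $(1+s^2)^{2k}\psi(s)$ is bounded, the kernel of $\psi(r\sqrt L)$ is bounded by $C\mu(B(x,r))^{-1/2}\mu(B(y,r))^{-1/2}$, and \eqref{eqn:kernel} follows.

We fix once and for all an admissible $\psi\ge0$ with $\psi(0)=1$. Note that $s^2\psi(s)$ is also admissible.

\subsection*{Dyadic cubes}
Let $\D=\bigcup_{j\in\mathbb Z}\D_j$ be a system of dyadic cubes as constructed by Christ~\cite{Christ}. There exist $\delta\in(0,1)$ and $\beta>0$ with the following properties. Each $\D_j$ partitions $X$ up to a null set, and the partitions are nested. A cube $Q\in\D_j$ has side length $\ell(Q)=\delta^j$, contains a ball of radius $c\,\ell(Q)$, and has diameter at most $C\ell(Q)$. For $0<\tau\le1$,
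\begin{equation}\label{eqn:boundary}
\mu(\partial_\tau Q)\lesssim\tau^\beta\mu(Q),\qquad
\partial_\tau Q=\big\{x:\max\{d(x,Q),d(x,X\setminus Q)\}\le\tau\ell(Q)\big\}.
\end{equation}
(Christ's theorem bounds the part of $\partial_\tau Q$ inside $Q$. For the remaining part, apply it to the neighboring cubes of the same generation.) Cubes of different generations are regarded as distinct, and inclusion between cubes refers to the tree order. We write $Q^*=\{x:d(x,Q)\le\ell(Q)\}$.

\subsection*{Weights}
The classes $A_p$ and $RH_s$ are defined with respect to $\mu$ and the balls of $X$, unless another measure is indicated. For $1<p<r<\infty$ we have, by~\cite[Lemma~4.4]{AM1},
\begin{equation}\label{eqn:dualweights}
v\in A_p\cap RH_{(r/p)'}\quad\Longleftrightarrow\quad v^{1-p'}\in A_{p'/r'}.
\end{equation}
If $s>1$, then a weight in $A_s$ belongs to $A_{s-\epsilon}$ for some $\epsilon>0$, and the Hardy--Littlewood maximal operator $M$ is bounded on the corresponding weighted $L^s$ space~\cite{ST}. The next lemma is a standard consequence (cf.~\cite{ST,GK}).

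\begin{lemma}\label{lemma:sum}
Let $1<p<r<\infty$ and $v\in A_p\cap RH_{(r/p)'}$. If $f_Q$ is supported in $Q^*$ and $\|f_Q\|_r\le\lambda_Q\mu(Q)^{1/r}$, then
\[
\Big\|\sum_Q|f_Q|\Big\|_{L^p(v\,d\mu)}\lesssim\Big\|\sum_Q\lambda_Q\one_Q\Big\|_{L^p(v\,d\mu)}.
\]
\end{lemma}

\begin{proof}
By H\"older's inequality, $\int|f_Q\zeta|\lesssim\lambda_Q\int_QM(|\zeta|^{r'})^{1/r'}$. By \eqref{eqn:dualweights}, the operator $\zeta\mapsto M(|\zeta|^{r'})^{1/r'}$ is bounded on $L^{p'}(v^{1-p'}d\mu)$. Sum in $Q$ and use duality.
\end{proof}

\subsection*{The conical square function}
Given an aperture $\lambda\ge1$, let
\[
S_\lambda f(x)=\bigg(\int_0^\infty\avgint_{B(x,\lambda t)}|t^2Le^{-t^2L}f|^2\,d\mu\,\frac{dt}t\bigg)^{1/2}.
\]
It is known that \eqref{D} and \eqref{UE} alone imply
\begin{equation}\label{eqn:square}
\|S_\lambda f\|_{L^p(v\,d\mu)}\lesssim\|f\|_{L^p(v\,d\mu)},\qquad1<p<\infty,\quad v\in A_p.
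\end{equation}
See Gong and Yan~\cite{GY} and Bui and Duong~\cite{BD}.

\section{Gradient estimates at a single scale}\label{section:harmonic}

In this section we reduce matters to $(H_q)$. Results of this kind appear in~\cite{CJKS}. We include a proof to make clear that no Poincar\'e inequality, not even a local one, is involved.

\begin{prop}\label{prop:single}
Let $2<q<\infty$. Then $(R_q)\Rightarrow(G_q)\Rightarrow(H_q)$. Moreover, suppose that $(H_q)$ holds and that $Lu=g$ in $2B$, where $|g|\le\Gamma$. Then
\begin{equation}\label{eqn:poisson}
\bigg(\avgint_B|\nabla u|^q\bigg)^{1/q}\lesssim\frac1{r(B)}\bigg(\avgint_{2B}u^2\bigg)^{1/2}+r(B)\,\Gamma.
\end{equation}
\end{prop}

\begin{proof}
The first implication follows from the analyticity of $e^{-tL}$ on $L^q$. To prove the second, let $h$ be harmonic in $2B$ and let $s=r(B)/4$. Take a cut-off $\chi$ with compact support in $2B$ that equals $1$ on $\frac32B$. By the Paley--Wiener theorem, $\psi_0(x)=(1-\psi(x))/x^2$ has a continuous Fourier transform supported in $(-1,1)$. Therefore, if $f\in L^2$ vanishes outside $B$, then $\psi_0(s\sqrt L)f\in H^1$ has compact support in $\frac32B$. This gives
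\[
\big\langle(I-\psi(s\sqrt L))(\chi h),f\big\rangle=s^2\,\E\big(\chi h,\psi_0(s\sqrt L)f\big)=0.
\]
Thus on $B$ we have $h=(1+s^2L)^{-1}F$, where $F=(1+s^2L)\psi(s\sqrt L)(\chi h)$. By \eqref{eqn:kernel}, $F$ is supported in $3B$ and $|F|\lesssim\avgint_{2B}|h|$. If we integrate $(G_q)$ in $t$ we get $\|\nabla(1+s^2L)^{-1}F\|_q\lesssim s^{-1}\|F\|_q$, and this yields $(H_q)$.

We now prove \eqref{eqn:poisson}. For $j\ge0$ let $r_j=8^{-j}r(B)$. Partition $B$ into sets $P_{j,z}\subset B(z,r_j/4)$, where $z$ runs over a maximal $r_j/8$-separated subset of $B$. Let $\omega_{j,z}\in H^1_0(B(z,r_j))$ solve $L\omega_{j,z}=g$ in $B(z,r_j)$, and define
\[
F_j=\sum_z\one_{P_{j,z}}|\nabla(u-\omega_{j,z})|.
\]
By \eqref{eqn:dirichlet}, $F_j\to|\nabla u|$ in $L^2(B)$. By \eqref{eqn:dirichlet} and $(H_q)$, $(\avgint_BF_0^q)^{1/q}$ is bounded by a multiple of the right-hand side of \eqref{eqn:poisson}.

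If $P_{j,z}$ meets $P_{j+1,z'}$, then $B(z',r_{j+1})\subset B(z,r_j)$. The function $\omega_{j,z}-\omega_{j+1,z'}$ is harmonic in the smaller ball, and its $L^2$ average there is at most $Cr_j^2\Gamma$. Each $z'$ is paired with a bounded number of points $z$, so $(H_q)$ gives $(\avgint_B|F_{j+1}-F_j|^q)^{1/q}\lesssim r_j\Gamma$. Summing in $j$ completes the proof.
\end{proof}

\section{A substitute for the reverse H\"older inequality}\label{section:RH}

In this section we show that the gradient of a harmonic function has little energy on a set that is thin at many consecutive scales. We assume $(H_q)$, fix $2<p_0<q$, and let $a=3D+2$. Given parameters $T\ge2$ and $N\ge1$, we write
\[
I_N(h,B)=\int_B\big(1+|\nabla h|^2+T^{-N}|\nabla h|^{p_0}\big)\,d\mu.
\]

\begin{prop}\label{prop:thin}
For every integer $k\ge0$ and every $N\ge1$ there is a constant $C$ with the following property. Let $T\ge2$ and $0<\gamma\le1$, let $B$ be a ball, and let $Z$ be a measurable set such that
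\begin{equation}\label{eqn:thin}
\mu(Z\cap B')\le\gamma\,\mu(B')\quad\text{for all balls }B'\subset2B\text{ with }r(B')\ge e^{-kT^3}r(B).
\end{equation}
Then for every $h$ harmonic in $2B$,
\begin{equation}\label{eqn:thin-est}
\int_{Z\cap B}|\nabla h|^2\le C\big(T^a\gamma^{1-2/q}+T^{-k}\big)\,I_N(h,2B).
\end{equation}
\end{prop}

\begin{remark}
If \eqref{eqn:RH} held, H\"older's inequality would give \eqref{eqn:thin-est} with the factor $\gamma^{1-2/q}$ alone. The point of the proposition is that the loss $T^a$ is a fixed power of $T$, while $k$ and $N$ are arbitrary.
\end{remark}

We need three lemmas. The first says that the values of a function cluster in a few intervals.

\begin{lemma}\label{lemma:values}
Let $h\in H^1(3B)$ and $0<\eta<1$. Let $g>0$ satisfy $g^2\ge\avgint_{3B}|\nabla h|^2$, and put $\sigma=g\,r(B)$. Then there exists $\Psi:\re\to[0,1]$, with Lipschitz constant at most $1/\sigma$, such that
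\[
\int_\re(1-\Psi(s))\,ds\lesssim\frac\sigma\eta,\qquad\int_{2B}\Psi(h)^2\,d\mu\lesssim\eta^{2/D}\mu(B).
\]
\end{lemma}

\begin{proof}
For $j\in\mathbb Z$ let $J_j=[j\sigma,(j+1)\sigma]$ and $W_j=\{x\in3B:\dist(h(x),J_j)\le\sigma\}$. Each point lies in at most four of the sets $W_j$. Call $j$ heavy if $\mu(W_j)>\eta\,\mu(3B)$; there are at most $4/\eta$ heavy indices. Let $H$ be the union of the heavy $J_j$, and define $\Psi(s)=\min\{1,\dist(s,H)/\sigma\}$, with $\Psi=1$ if $H$ is empty. The first estimate is immediate.

Now suppose that $j$ is not heavy. Let $\chi$ be a cut-off that equals $1$ on $2B$, has compact support in $3B$, and satisfies $|\nabla\chi|\lesssim1/r(B)$. Apply \eqref{eqn:FK} to $\chi\,(1-\dist(h,J_j)/\sigma)_+$, which vanishes outside $W_j$. We get
\[
\mu(\{x\in2B:h(x)\in J_j\})\lesssim\eta^{2/D}\int_{W_j}\big(g^{-2}|\nabla h|^2+1\big).
\]
If $\Psi(h(x))\ne0$, then $h(x)\in J_j$ for some such $j$. The second estimate follows by summing over these $j$.
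\end{proof}

The second lemma is an elementary trace inequality.

\begin{lemma}\label{lemma:trace}
Let $0\le\nu\le\Theta$, and suppose that for some $s>0$ we have $\avgint_{B(y,s)}\nu\le G$ for all $y\in X$. Then for all $u\in H^1$,
\[
\int u^2\nu\,d\mu\lesssim\Theta s^2\int|\nabla u|^2\,d\mu+G\int u^2\,d\mu.
\]
\end{lemma}

\begin{proof}
Let $u_s=\psi(s\sqrt L)u$. By the spectral theorem, $\|u-u_s\|_2\lesssim s\|\nabla u\|_2$. By \eqref{eqn:kernel}, $u_s(x)^2\lesssim\avgint_{B(x,s)}u^2$. Fubini's theorem and doubling then give $\int u_s^2\nu\lesssim G\int u^2$.
\end{proof}

In the third lemma we find a scale at which the gaps between the clusters can be removed.

\begin{lemma}\label{lemma:step}
Given $N\ge1$ there exists $T_0$ such that the following holds for $T\ge T_0$. Let $h$ be harmonic in $2B$. Then $B$ can be covered by balls $B_i$ with a common radius $r\geq e^{-T^3}r(B)$, such that the balls $12B_i$ lie in $2B$ and have bounded overlap. Moreover, there are functions $h_i$, harmonic in $4B_i$, such that
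\begin{gather}
\sum_i\int_{2B_i}|\nabla(h-h_i)|^2\lesssim T^{-1}I_N(h,2B),\label{eqn:step1}\\
\sum_i\mu(B_i)\bigg(\avgint_{2B_i}|\nabla h_i|^q\bigg)^{s/q}\lesssim T^{as/2}\int_{2B}(1+|\nabla h|^s),\qquad s\in\{2,p_0\}.\label{eqn:step2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\varphi=|\nabla h|^2\one_{2B}$ and $J=\lfloor T^2\rfloor$. Let $\Theta=T^{N_1}$, where $N_1\ge3$ depends only on $N$ and $p_0$ and is so large that $(T^2/\Theta)^{p_0/2-1}\le T^{-N-1}$. Put $r_n=\Theta^{-n}r(B)$. For $T_0$ large we have
\[
r_1\le r(B)/20,\qquad r_J\ge e^{-T^3}r(B),\qquad\log_2\Theta\le(J-1)/T.
\]

We first choose the scale. For $1\le n\le J$ let
\[
G_n(y)=1+\sum_{l=1}^n\avgint_{B(y,r_l)}\varphi,\qquad Y=\{\varphi>\Theta\}\cup\{G_J>\Theta\}.
\]
Averaging operators are uniformly bounded on $L^s$ for $s\geq1$, so $\|G_J-1\|_{p_0/2}\lesssim J\|\varphi\|_{p_0/2}$. By Chebyshev's and H\"older's inequalities,
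\begin{equation}\label{eqn:Y}
\int_Y\varphi\lesssim(J/\Theta)^{p_0/2-1}\int\varphi^{p_0/2}\le T^{-1}I_N(h,2B).
\end{equation}
For $1\le n<J$ let $X_n=\{y\notin Y:G_{n+1}(y)>2G_n(y)\}$. Outside $Y$ we have $1\le G_1\le\dots\le G_J\le\Theta$, so each point lies in at most $\log_2\Theta$ of the sets $X_n$. Hence we can fix $n$ such that
\begin{equation}\label{eqn:Xn}
\int_{X_n}\varphi\le T^{-1}\int\varphi.
\end{equation}

Let $r=r_n$, let $\{x_i\}$ be a maximal $r$-separated subset of $B$, and put $B_i=B(x_i,r)$. Define $g_i\ge1$ by
\[
g_i^2=1+\sum_{l=1}^n\avgint_{B(x_i,12r_l)}\varphi.
\]
Then $g_i^2\ge\avgint_{12B_i}\varphi$, and $G_n\lesssim g_i^2$ on $4B_i$. For $y\in B_i$ we also have $g_i^2\lesssim1+\sum_{l\le n}\avgint_{B(y,13r_l)}\varphi$. Since $n\le T^2$, it follows that
\begin{equation}\label{eqn:gi}
\sum_i\mu(B_i)g_i^s\lesssim T^s\int_{2B}(1+|\nabla h|^s),\qquad s\in\{2,p_0\}.
\end{equation}

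We next estimate the energy in the gaps. Let $\Psi_i$ be given by Lemma~\ref{lemma:values} for the ball $4B_i$, with $g=g_i$ and $\eta=T^{-3D/2}$. Let $\chi_i$ be a cut-off that equals $1$ on $4B_i$, has compact support in $8B_i$, and satisfies $|\nabla\chi_i|\lesssim1/r$. Then $u_i=\chi_i\Psi_i(h)$ satisfies
\[
\int u_i^2\lesssim T^{-3}\mu(B_i),\qquad\int|\nabla u_i|^2\lesssim r^{-2}\mu(B_i).
\]
Let $\nu_i=\varphi\,\one_{4B_i\setminus(Y\cup X_n)}$, so that $\nu_i\le\Theta$. Suppose that a ball $B(y,r_{n+1}/2)$ contains a point $z\in4B_i\setminus(Y\cup X_n)$. Then
\[
\avgint_{B(y,r_{n+1}/2)}\nu_i\lesssim\avgint_{B(z,r_{n+1})}\varphi=G_{n+1}(z)-G_n(z)\le G_n(z)\lesssim g_i^2.
\]
If it contains no such point, the average is zero. Since $r_{n+1}=r/\Theta$, Lemma~\ref{lemma:trace} gives
\[
\int u_i^2\nu_i\lesssim(\Theta^{-1}+T^{-3}g_i^2)\mu(B_i).
\]
Sum in $i$ and use \eqref{eqn:Y}, \eqref{eqn:Xn} and \eqref{eqn:gi} with $s=2$. This yields
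\begin{equation}\label{eqn:gaps}
\sum_i\int_{4B_i}\Psi_i(h)^2|\nabla h|^2\lesssim T^{-1}I_N(h,2B).
\end{equation}

Finally, we define $h_i$. Let $\Phi_i(s)=\int_0^s(1-\Psi_i)$, and let $h_i$ be the harmonic function in $4B_i$ with $h_i-\Phi_i(h)\in H^1_0(4B_i)$. Then $h-h_i$ is harmonic in $4B_i$ and has the boundary values of $h-\Phi_i(h)$. The gradient of the latter function has length $\Psi_i(h)|\nabla h|$. Thus \eqref{eqn:step1} follows from the Dirichlet principle and \eqref{eqn:gaps}.

By Lemma~\ref{lemma:values}, $|\Phi_i|\lesssim rg_i/\eta$. Further,
\[
\|\nabla(h_i-\Phi_i(h))\|_{L^2(4B_i)}\le\|\nabla\Phi_i(h)\|_{L^2(4B_i)}\lesssim g_i\,\mu(B_i)^{1/2}.
\]
Hence by \eqref{eqn:FK}, $(\avgint_{4B_i}h_i^2)^{1/2}\lesssim rg_i/\eta$. Now $(H_q)$ gives $(\avgint_{2B_i}|\nabla h_i|^q)^{1/q}\lesssim T^{3D/2}g_i$, and \eqref{eqn:step2} follows from \eqref{eqn:gi}.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:thin}}]
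We argue by induction on $k$, proving the result for all $N$ at once. The case $k=0$ is trivial. Let $k\ge1$ and fix $N$. We may assume that $T\ge T_0$, since otherwise \eqref{eqn:thin-est} holds with $C=T_0^k$. Take $B_i$ and $h_i$ from Lemma~\ref{lemma:step}.

By \eqref{eqn:thin}, $\mu(Z\cap B_i)\le\gamma\mu(B_i)$. H\"older's inequality and \eqref{eqn:step2} with $s=2$ give
\begin{equation}\label{eqn:goodpart}
\sum_i\int_{Z\cap B_i}|\nabla h_i|^2\lesssim T^a\gamma^{1-2/q}I_N(h,2B).
\end{equation}

To estimate the remainder, let $\tilde h_i=T^{1/2}(h-h_i)$ and $N'=N+(a+1)p_0/2$. By \eqref{eqn:step1}, and by \eqref{eqn:step2} with $s=p_0$,
\[
\sum_iI_{N'}(\tilde h_i,2B_i)\lesssim\mu(B)+I_N(h,2B)+T^{(a+1)p_0/2-N'}\int_{2B}(1+|\nabla h|^{p_0})\lesssim I_N(h,2B).
\]
Since $r\ge e^{-T^3}r(B)$, the set $Z$ satisfies \eqref{eqn:thin} on each $B_i$ with $k-1$ in place of $k$. We apply the induction hypothesis, with $k-1$ and $N'$, to each $\tilde h_i$ and get
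\[
\sum_i\int_{Z\cap B_i}|\nabla(h-h_i)|^2\lesssim T^{-1}\big(T^a\gamma^{1-2/q}+T^{1-k}\big)I_N(h,2B).
\]
Together with \eqref{eqn:goodpart} this proves \eqref{eqn:thin-est}.
\end{proof}

\section{Estimates for sums of atoms}\label{section:atoms}

In this section we prove the inequality that lets us sum over scales. We continue to assume $(H_q)$.

\begin{defi}\label{defi:atoms}
A \emph{system of atoms} consists of functions $u_Q$ in the domain of $L$ and numbers $c_Q\ge0$, $Q\in\D$, such that $u_Q$ is supported in $Q^*$,
\begin{equation}\label{eqn:atom1}
\|Lu_Q\|_\infty\le\frac{c_Q}{\ell(Q)},\qquad\|\nabla u_Q\|_q\le c_Q\,\mu(Q)^{1/q},
\end{equation}
and for every finite $\cS\subset\D$ the sum $u_\cS=\sum_{Q\in\cS}u_Q$ satisfies
\begin{equation}\label{eqn:atom2}
\|\nabla u_\cS\|_2^2\le\sum_{Q\in\cS}c_Q^2\,\mu(Q).
\end{equation}
\end{defi}

For a finite family $\cS$ we write
\[
E_\cS=\bigcup_{Q\in\cS}Q,\qquad\kappa(\cS)=\Big\|\sum_{Q\in\cS}c_Q^2\one_Q\Big\|_\infty^{1/2}.
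\]
By considering the maximal cubes of $\cS$, we see that $u_\cS$ is supported in a set of measure at most $C\mu(E_\cS)$.

\begin{prop}\label{prop:atoms}
Let $2<p<q$. There is a constant $A$ such that for every system of atoms, every finite $\cS\subset\D$ and every $K>0$,
\begin{equation}\label{eqn:weak}
\mu(\{|\nabla u_\cS|>K\})\le\bigg(\frac{A\,\kappa(\cS)}K\bigg)^p\mu(E_\cS).
\end{equation}
\end{prop}

\begin{proof}
Fix a system of atoms and a finite family $\cF\subset\D$. Let $A$ be the least constant such that \eqref{eqn:weak} holds for all $\cS\subset\cF$ and all $K>0$. It is finite by \eqref{eqn:atom1}. We must bound $A$ independently of $\cF$ and of the system, and we may assume that $A>1$.

Choose $\cS\subset\cF$ and $K$ for which \eqref{eqn:weak} is sharp up to a factor of $2$. After multiplying the system by a constant we have $\kappa(\cS)=1$ and, with $E=E_\cS$,
\begin{equation}\label{eqn:extremal}
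\mu(\{|\nabla u_\cS|>K\})\ge\tfrac12(A/K)^p\mu(E).
\end{equation}
By \eqref{eqn:atom2} the left-hand side is at most $K^{-2}\mu(E)$, so $A^p\le2K^{p-2}$. It will therefore suffice to show that $K\lesssim1$. We assume from now on that $K$ is large; in particular, $A\le K$.

\medskip
\emph{Choice of the parameters.} Fix $2<p_0<p<p_1<q$. Since $p>2$, there is an integer $m$ such that
\begin{equation}\label{eqn:m}
(m+1)\,2^p\,(2/m)^{p/2}\le\tfrac14.
\end{equation}
Fix $\epsilon>0$ so small that
\begin{equation}\label{eqn:eps}
a\epsilon\le1-p/q,\qquad3\epsilon p_1\le(p_1-p)/2,
\end{equation}
and then fix integers $k\ge p/\epsilon$ and $N\ge p_0/\epsilon$. None of these depends on $K$ or $A$, and implicit constants may depend on all of them. Finally, let
\[
T=K^\epsilon,\qquad\tau=K^{-(p+1)/\beta},\qquad\vartheta=\tau e^{-kT^3}.
\]
Note that $\log(1/\vartheta)\lesssim T^3$.

\medskip
\emph{The division into blocks.} For $Q\in\cS$ let
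\[
b(Q)=\Big\lfloor m\sum_{Q'\in\cS,\ Q'\supsetneq Q}c_{Q'}^2\Big\rfloor\in\{0,\dots,m\}.
\]
This index does not decrease when we pass to a subcube. For $1\le b\le m$ let $\cC_b$ be the family of maximal cubes in $\{Q\in\cS:b(Q)\ge b\}$. Let $\cB$ consist of those $Q\in\cS$ for which at least one of the following holds:
\begin{itemize}
\item $c_Q^2>1/m$;
\item $Q\subset R$ and $\ell(Q)\ge\vartheta\ell(R)$ for some $R\in\cC_1\cup\dots\cup\cC_m$.
\end{itemize}
For $0\le b\le m$ let $\cS_b=\{Q\in\cS\setminus\cB:b(Q)=b\}$, and define
\[
U_b=u_{\cS_b},\qquad Z_b=\{|\nabla U_b|>K/(4m)\}.
\]
Then $u_\cS=u_\cB+\sum_bU_b$, and so
\begin{equation}\label{eqn:split}
\{|\nabla u_\cS|>K\}\subset\{|\nabla u_\cB|>K/4\}\cup\bigcup_b\{|\nabla U_b|>K/2\}\cup\bigcup_{b<b'}(Z_b\cap Z_{b'}).
\end{equation}

We estimate the first set. Since $\kappa(\cS)=1$, we have $c_Q\le1$ on $\cS$ and
\[
\sum_{Q\in\cB}\one_Q\lesssim m\big(1+\log(1/\vartheta)\big)\one_E\lesssim T^3\one_E.
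\]
By \eqref{eqn:atom1} and Lemma~\ref{lemma:sum} with $v=1$, $\|\nabla u_\cB\|_{p_1}\lesssim T^3\mu(E)^{1/p_1}$. By \eqref{eqn:eps},
\begin{equation}\label{eqn:first}
\mu(\{|\nabla u_\cB|>K/4\})\lesssim K^{-p-(p_1-p)/2}\mu(E).
\end{equation}

Next consider a chain of cubes in $\cS_b$. The sum of $c_Q^2$ over all but its smallest cube is less than $1/m$, and the smallest cube contributes at most $1/m$. Thus $\kappa(\cS_b)^2\le2/m$. The definition of $A$ and \eqref{eqn:m} give
\begin{equation}\label{eqn:second}
\sum_{b=0}^m\mu(\{|\nabla U_b|>K/2\})\le\tfrac14(A/K)^p\mu(E).
\end{equation}

\medskip
\emph{The interaction of two blocks.} Fix $b<b'$. We claim that
\begin{equation}\label{eqn:third}
\mu(Z_b\cap Z_{b'})\lesssim K^{-(1-p/q)}(A/K)^p\mu(E).
\end{equation}
Write $\cC=\cC_{b'}$. These cubes are disjoint, and no cube of $\cS_b$ is contained in one of them. On the other hand, each $Q\in\cS_{b'}$ is contained in some $R\in\cC$, and $\ell(Q)<\vartheta\ell(R)$. Let $\Omega=\bigcup_{R\in\cC}\partial_{10\tau}R$. By \eqref{eqn:boundary},
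\begin{equation}\label{eqn:Omega}
\mu(\Omega)\lesssim K^{-p-1}\mu(E).
\end{equation}
Since $\vartheta\le\tau$, up to a null set $Z_{b'}\setminus\Omega$ is contained in $\bigcup_{R\in\cC}R$.

For each $R\in\cC$, cover $R\setminus\Omega$ by balls $B$ of radius $\tau\ell(R)$, centered at a maximal $\tau\ell(R)$-separated subset of $R\setminus\Omega$. The balls $4B$ lie in $R$ and have bounded overlap. Fix one such $B$. Its center is not in $\Omega$, and so
\begin{equation}\label{eqn:far}
d(4B,X\setminus R)\ge6\tau\ell(R),\qquad d(4B,R')\ge6\tau\ell(R')\quad\text{for }R'\in\cC\setminus\{R\}.
\end{equation}

We first show that $Z_{b'}$ is thin in $2B$. Let $B'\subset2B$ be a ball with $r(B')\ge e^{-kT^3}r(B)=\vartheta\ell(R)$, and let $\cS'$ consist of the cubes $Q\in\cS_{b'}$ such that $Q^*$ meets $B'$. By \eqref{eqn:far} these cubes lie in $R$. Hence $\ell(Q)<r(B')$, and so $\mu(E_{\cS'})\lesssim\mu(B')$. Since $U_{b'}=u_{\cS'}$ on $B'$, the definition of $A$ gives
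\[
\mu(Z_{b'}\cap B')\le(4mA/K)^p\mu(E_{\cS'})\lesssim(A/K)^p\mu(B').
\]
Thus $Z=Z_{b'}$ satisfies \eqref{eqn:thin} with $\gamma=\min\{1,C(A/K)^p\}$.

We next show that $U_b$ is almost harmonic in $4B$. Suppose that $Q\in\cS_b$ and $Q^*$ meets $4B$. Then $Q$ is either an ancestor of $R$ or disjoint from $R$. In both cases $\ell(Q)\ge r(B)$; in the second case this follows from \eqref{eqn:far}. In each generation the sets $Q^*$ have bounded overlap, so by \eqref{eqn:atom1}, $|LU_b|\lesssim1/r(B)$ in $4B$. Write $U_b=h+\omega$, where $h$ is harmonic in $4B$ and $\omega\in H^1_0(4B)$. By \eqref{eqn:dirichlet} and \eqref{eqn:poisson}, $\avgint_{2B}|\nabla\omega|^q\lesssim1$. Consequently,
\[
\int_{Z_{b'}\cap B}|\nabla\omega|^2\lesssim\gamma^{1-2/q}\mu(B),\qquad I_N(h,2B)\lesssim I_N(U_b,2B).
\]
If we apply Proposition~\ref{prop:thin} to $h$, we get
\begin{equation}\label{eqn:oneball}
\int_{Z_{b'}\cap B}|\nabla U_b|^2\lesssim\big(T^a\gamma^{1-2/q}+T^{-k}\big)I_N(U_b,2B).
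\end{equation}

We now sum over $B$ and $R$. By \eqref{eqn:atom2}, $\|\nabla U_b\|_2^2\le\mu(E)$. The function $U_b$ is supported in a set of measure at most $C\mu(E)$, so the weak type bound \eqref{eqn:weak} implies
\[
\|\nabla U_b\|_{p_0}^{p_0}\lesssim A^{p_0}\mu(E)\le T^N\mu(E).
\]
Therefore the terms $I_N(U_b,2B)$ sum to at most $C\mu(E)$. By \eqref{eqn:oneball} and Chebyshev's inequality,
\[
\mu\big((Z_b\cap Z_{b'})\setminus\Omega\big)\lesssim K^{-2}\Big(K^{a\epsilon}(A/K)^{p-2p/q}+K^{-p}\Big)\mu(E).
\]
Since $A>1$, by \eqref{eqn:eps} we have
\[
K^{-2+a\epsilon}(A/K)^{p-2p/q}\le K^{a\epsilon-2(1-p/q)}(A/K)^p\le K^{-(1-p/q)}(A/K)^p.
\]
Together with \eqref{eqn:Omega} this proves \eqref{eqn:third}.

\medskip
To finish, insert \eqref{eqn:first}, \eqref{eqn:second} and \eqref{eqn:third} into \eqref{eqn:split}, and compare the result with \eqref{eqn:extremal}. After dividing by $(A/K)^p\mu(E)$ we are left with
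\[
\tfrac12\le\tfrac14+CK^{-(p_1-p)/2}+CK^{-(1-p/q)}.
\]
Hence $K\lesssim1$, and so $A\lesssim1$.
\end{proof}

\section{Riesz transform estimates}\label{section:riesz}

In this section we prove our main result. Theorem~\ref{thm:special} follows from it by taking $v=1$ and using Proposition~\ref{prop:single}.

\begin{theor}\label{thm:main}
Let $X$ be a Dirichlet space as in Section~\ref{section:prelim} that satisfies \eqref{D} and \eqref{UE}. Suppose that $(G_q)$ or $(H_q)$ holds for some $2<q<\infty$. If $1<p<q$ and $v\in A_p\cap RH_{(q/p)'}$, then for all $u\in H^1$,
\begin{equation}\label{eqn:main}
\|\nabla u\|_{L^p(v\,d\mu)}\lesssim\|L^{1/2}u\|_{L^p(v\,d\mu)}.
\end{equation}
\end{theor}

\begin{remark}
This is the class of weights obtained with the help of the Poincar\'e inequality in~\cite{AM4} and, for real symmetric coefficients, in~\cite[Proposition~9.1]{CMR}. The latter result also allows complex coefficients. Our proof does not, because Lemma~\ref{lemma:step} truncates real-valued solutions.
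\end{remark}

\begin{proof}
By Proposition~\ref{prop:single} we may assume $(H_q)$. Fix $f\in L^2$. We first construct a system of atoms. Normalize $c_\psi>0$ by $c_\psi\int_0^\infty s^2\psi(s)e^{-s^2}\,ds=1$, and let $F_t=c_\psi t^2Le^{-t^2L}f$. Since $L$ is injective, the spectral theorem gives
\begin{equation}\label{eqn:calderon}
f=\int_0^\infty t\sqrt L\,\psi(t\sqrt L)F_t\,\frac{dt}t
\end{equation}
in $L^2$. By duality it also gives, for any $L^2$-valued function $t\mapsto\tilde F_t$,
\begin{equation}\label{eqn:synthesis}
\bigg\|\int_0^\infty t\sqrt L\,\psi(t\sqrt L)\tilde F_t\,\frac{dt}t\bigg\|_2^2\lesssim\int_0^\infty\|\tilde F_t\|_2^2\,\frac{dt}t.
\end{equation}
For $Q\in\D$ define
\[
u_Q=\int_{\delta\ell(Q)}^{\ell(Q)}t\,\psi(t\sqrt L)(\one_QF_t)\,\frac{dt}t,\qquad
c_Q^2=C_0\int_{\delta\ell(Q)}^{\ell(Q)}\avgint_Q|F_t|^2\,d\mu\,\frac{dt}t.
\]
Then $u_Q$ is supported in $Q^*$. By \eqref{eqn:kernel}, applied to $\psi(s)$ and to $s^2\psi(s)$,
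\[
\ell(Q)^{-1}\|u_Q\|_\infty+\ell(Q)\|Lu_Q\|_\infty\lesssim C_0^{-1/2}c_Q.
\]
If $C_0$ is a sufficiently large constant, then \eqref{eqn:atom1} follows from this and \eqref{eqn:poisson}, and \eqref{eqn:atom2} follows from \eqref{eqn:synthesis}. So we have a system of atoms.

Since $\sum_Qc_Q^2\mu(Q)\lesssim\|f\|_2^2$, \eqref{eqn:calderon} and \eqref{eqn:synthesis} show that
\begin{equation}\label{eqn:converge}
L^{1/2}u_\cS\to f\quad\text{in }L^2\text{ as the finite family }\cS\text{ increases to }\D.
\end{equation}
Moreover, for a fixed aperture $\lambda$ we have
\[
\mathfrak s:=\Big(\sum_{Q\in\D}c_Q^2\one_Q\Big)^{1/2}\lesssim S_\lambda f.
\]

We claim that for every finite $\cS$,
\begin{equation}\label{eqn:finite}
\|\nabla u_\cS\|_{L^p(v\,d\mu)}\lesssim\|f\|_{L^p(v\,d\mu)}.
\end{equation}
By \eqref{eqn:dualweights} and the openness of the Muckenhoupt classes, there exists $r$ with $\max\{p,2\}<r<q$ such that $v\in A_p\cap RH_{(r/p)'}$. We may discard the cubes with $c_Q=0$. For $j\in\mathbb Z$ let
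\[
\cS^j=\Big\{Q\in\cS:4^{j-1}<\sum_{Q'\in\cS,\ Q'\supseteq Q}c_{Q'}^2\le4^j\Big\}.
\]
Let $\mathcal M_j$ be the family of maximal cubes of $\cS^j$. For $R\in\mathcal M_j$, let $\cS^j(R)$ consist of the cubes of $\cS^j$ contained in $R$. Then $\kappa(\cS^j(R))\le2^j$, and $u_{\cS^j(R)}$ is supported in $R^*$. Proposition~\ref{prop:atoms}, applied with an exponent between $r$ and $q$, gives
\[
\|\nabla u_{\cS^j(R)}\|_r\lesssim2^j\mu(R)^{1/r}.
\]
The cubes of $\mathcal M_j$ are disjoint and lie in $\{\mathfrak s>2^{j-1}\}$. Therefore, by Lemma~\ref{lemma:sum} and \eqref{eqn:square},
\[
\|\nabla u_\cS\|_{L^p(v\,d\mu)}\lesssim\Big\|\sum_j\sum_{R\in\mathcal M_j}2^j\one_R\Big\|_{L^p(v\,d\mu)}\lesssim\|\mathfrak s\|_{L^p(v\,d\mu)}\lesssim\|f\|_{L^p(v\,d\mu)}.
\]
This proves \eqref{eqn:finite}.

Finally, given $u\in H^1$, take $f=L^{1/2}u$. By \eqref{eqn:converge}, $|\nabla u_\cS|\to|\nabla u|$ in $L^2$. Inequality \eqref{eqn:main} now follows from \eqref{eqn:finite} and Fatou's lemma.
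\end{proof}

\section{Reverse inequalities and unweighted estimates}\label{section:reverse}

In this section we give two consequences of our results. We keep the hypotheses of Theorem~\ref{thm:main}. The first consequence is a reverse inequality. Such inequalities are usually derived from a Calder\'on--Zygmund decomposition of Sobolev functions~\cite{AC,CMR}, which again depends on a Poincar\'e inequality.

\begin{corol}\label{cor:reverse}
If $q'<p<\infty$ and $v\in A_{p/q'}$, then for all $u\in H^1$,
\[
\|L^{1/2}u\|_{L^p(v\,d\mu)}\lesssim\|\nabla u\|_{L^p(v\,d\mu)}.
\]
In particular, $\|L^{1/2}u\|_p\approx\|\nabla u\|_p$ for $q'<p<q$.
\end{corol}

\begin{proof}
By \eqref{eqn:dualweights}, $\tilde v=v^{1-p'}\in A_{p'}\cap RH_{(q/p')'}$. Given $f\in L^2\cap L^{p'}(\tilde v\,d\mu)$, form the functions $u_\cS$ from $f$ as in the previous section. By \eqref{eqn:converge} and \eqref{eqn:finite},
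\[
|\langle L^{1/2}u,f\rangle|=\lim_\cS|\E(u,u_\cS)|\lesssim\|\nabla u\|_{L^p(v\,d\mu)}\|f\|_{L^{p'}(\tilde v\,d\mu)}.
\]
The result follows by duality.
\end{proof}

For the second consequence we change the measure, as was done on $\re^n$ in~\cite[Section~11]{CMR}. Let $X$ be a complete, connected, non-compact Riemannian manifold with volume element $dx$, and let $w>0$ be smooth. Take $d\mu=w\,dx$ and $L=L_w=-w^{-1}\Div(w\nabla)$. We continue to assume \eqref{D}, \eqref{UE}, and $(G_q)$ or $(H_q)$, all with respect to $\mu$.

\begin{corol}\label{cor:unweighted}
If $1<p<q$ and $w\in A_{q/p}(dx)\cap RH_{p'}(dx)$, then for all $u\in C_c^\infty(X)$,
\[
\|\nabla u\|_{L^p(dx)}\lesssim\|L_w^{1/2}u\|_{L^p(dx)}.
\]
If $q'<p<q$ and $w\in A_{q/p}(dx)\cap RH_{(p/q')'}(dx)$, then
\[
\|L_w^{1/2}u\|_{L^p(dx)}\approx\|\nabla u\|_{L^p(dx)}.
\]
\end{corol}

\begin{proof}
Let $v=w^{-1}$, so that $v\,d\mu=dx$. Writing out the definitions shows that, for $1<s<\infty$, $v\in A_s$ exactly when $w\in RH_{s'}(dx)$, and $v\in RH_s$ exactly when $w\in A_{s'}(dx)$. The first estimate is therefore \eqref{eqn:main}. For the second, combine the first with Corollary~\ref{cor:reverse}, noting that $RH_{(p/q')'}(dx)\subset RH_{p'}(dx)$.
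\end{proof}

\end{document}
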